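\documentclass{amsart}

\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ws}{\mathrm{W}^*}
\DeclareMathOperator{\sa}{sa}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
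\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rate}{rate}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{Continuous potentials for optimal couplings in free probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 46L53; Secondary: 46L54, 49Q22}

\begin{abstract}
Gangbo, Jekel, Nam, and Shlyakhtenko proved a Monge--Kantorovich duality for the Biane--Voiculescu Wasserstein distance, in which the convex potentials need not be continuous under convergence in non-commutative law. We show that, contrary to their expectation, optimal convex potentials can always be chosen to be uniform limits of trace polynomials on each operator-norm ball. The dual infimum is unchanged if one allows only convex potentials that are limits of single traces $\tau(p(X))$, but for $m \geq 2$ variables it need not be attained in this smaller class. The proof rests on an insertion theorem for $E$-convex functions. As a consequence, the interior points of a displacement interpolation are related by Lipschitz maps that are limits of trace polynomials, and $\exp(\chi/m)$ is concave along the interior, where $\chi$ is Voiculescu's microstates free entropy. We also obtain a free analog of Strassen's theorem on the convex order.
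\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}

In free probability, the distribution of a self-adjoint $m$-tuple in a tracial von Neumann algebra is recorded by its non-commutative law, that is, by its mixed moments. Two basic quantities of information geometry have counterparts for such laws, namely Voiculescu's microstates free entropy $\chi$ \cite{VoiculescuFE2} and the Wasserstein distance of Biane and Voiculescu \cite{BV}. Classically, the two are linked by Monge--Kantorovich duality. Optimal couplings are supported on subdifferentials of convex functions, and from this McCann \cite{McCann} deduced that entropy is concave along Wasserstein geodesics. In the free setting, Guionnet and Shlyakhtenko \cite{GS} constructed monotone transport near the semicircular law, and Gangbo, Jekel, Nam, and Shlyakhtenko \cite{GJNS} proved a duality theorem for arbitrary laws.

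The potentials of \cite{GJNS}, called $E$-convex functions, are not required to be continuous under convergence of moments, or \emph{weak-$*$ convergence}. This limits their use, since matrix approximations generally converge in no stronger sense. Nor is continuity automatic, because the Wasserstein topology is strictly finer than the weak-$*$ topology when $m > 1$. The issue is raised in \cite[\S 6.1]{GJNS}, where the authors express doubt that weak-$*$ continuous optimizers always exist. Later work has proceeded on the same expectation; see \cite[\S 1]{JekelTypes}, \cite[\S 1.2]{JekelInfo}, and \cite[\S 1.1]{JekelChron}. The difficulty is that potentials are built as Legendre transforms, while weak-$*$ continuous functions are not closed under partial suprema.

The strongest results so far avoid this difficulty by changing the setting. Jekel \cite[Theorem 1.1]{JekelTypes} replaced laws by complete types in the sense of model theory, and proved duality for the corresponding distance with convex definable predicates, which may involve suprema and infima over the ambient algebra. He estimated the entropy of types along geodesics in \cite{JekelInfo}. After a further enlargement of the test functions, he proved geodesic concavity for a new entropy of \emph{chronological types} in \cite{JekelChron}. These theorems concern distances and entropies different from those of \cite{BV,VoiculescuFE2}.

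We show that continuous duality holds for the original distance, with potentials that involve no quantifiers. We then use it to prove displacement concavity for the original entropy.

\subsection{Main results}

We use the framework of \cite{GJNS}; see \S \ref{sec:background} for further background. For a tracial $\Ws$-algebra $\cA$, write $H(\cA) = L^2(\cA)_{\sa}^m$, with inner product $\ip{X,Y} = \sum_j \tau(X_jY_j)$, and let $D_R(\cA)$ be the set of $X \in H(\cA)$ with $\max_j \norm{X_j}_\infty \leq R$. The law of a bounded tuple $X$ is $\lambda_X$. The set of all laws is $\Sigma_m$, and $\Sigma_{m,R}$ consists of the laws of tuples bounded by $R$. A \emph{coupling} of $\mu,\nu \in \Sigma_m$ is a triple $(\cA,X,Y)$ with $\lambda_X = \mu$ and $\lambda_Y = \nu$. It is \emph{optimal} if $\ip{X,Y}$ takes its largest possible value $C(\mu,\nu)$, or equivalently if $\norm{X-Y}_2$ takes its least possible value $d_W^{(2)}(\mu,\nu)$.

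A \emph{tracial $\Ws$-function} $f$ is a family of functions on the spaces $H(\cA)$ that is compatible with trace-preserving embeddings. For bounded $X$, the value $f(X)$ depends only on $\mu = \lambda_X$ and is written $\mu(f)$. Such a function is \emph{$E$-convex} if it is convex and lower semi-continuous on each $H(\cA)$ and does not increase under trace-preserving conditional expectations. A pair $(f,g)$ is \emph{admissible} if $f(X) + g(Y) \geq \ip{X,Y}$ for all $\cA$ and all $X,Y \in H(\cA)$. The duality of \cite[Proposition 1.3]{GJNS} says that $C(\mu,\nu)$ is the minimum of $\mu(f) + \nu(g)$ over admissible $E$-convex pairs with values in $(-\infty,\infty]$.

\begin{definition}
A real-valued tracial $\Ws$-function $f$ is \emph{weak-$*$ continuous} if $\mu \mapsto \mu(f)$ is weak-$*$ continuous on $\Sigma_{m,R}$ for every $R$. It is \emph{mixture-affine} if $\mu \mapsto \mu(f)$ is affine on the convex set $\Sigma_m$.
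\end{definition}

A \emph{scalar trace polynomial} is a real polynomial in the quantities $\tau(p(X))$, where $p$ ranges over self-adjoint non-commutative polynomials. By the Stone--Weierstrass theorem, $f$ is weak-$*$ continuous exactly when it is a uniform limit of scalar trace polynomials on each operator-norm ball. It is both weak-$*$ continuous and mixture-affine exactly when the approximants can be taken to be single traces $\tau(p(X))$ \cite[\S I.1]{Alfsen}. These last functions are the direct analogs of the classical potentials $X \mapsto \mathbb{E}\,\phi(X)$.

\begin{theorem} \label{thm:duality}
Let $\mu,\nu \in \Sigma_m$ and $\epsilon > 0$. Each of the following conditions is satisfied by some admissible pair $(f,g)$ of real-valued $E$-convex functions.
\begin{enumerate}[(1)]
\item $f$ and $g$ are weak-$*$ continuous, and $\mu(f) + \nu(g) = C(\mu,\nu)$.
\item $f$ and $g$ are weak-$*$ continuous and mixture-affine, and $\mu(f) + \nu(g) \leq C(\mu,\nu) + \epsilon$.
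\item $f$ and $g$ are mixture-affine, and $\mu(f) + \nu(g) = C(\mu,\nu)$.
\end{enumerate}
For the proof, see \S \ref{subsec:duality}.
\end{theorem}

Part (1) settles the issue raised in \cite[\S 6.1]{GJNS}. Altogether, the theorem provides any two of continuity, affinity, and exact optimality. This cannot be improved.

\begin{proposition} \label{prop:sharp}
For every $m \geq 2$, there exist $\mu,\nu \in \Sigma_m$ such that $\mu(f) + \nu(g) > C(\mu,\nu)$ for every admissible pair of weak-$*$ continuous mixture-affine functions, convex or not. See \S \ref{sec:sharp}.
\end{proposition}

As a first application, part (2) yields an analog of Strassen's theorem \cite{Strassen}.

\begin{corollary} \label{cor:Strassen}
Two laws $\mu,\nu \in \Sigma_m$ admit a coupling with $X = E_{\Ws(X)}[Y]$ if and only if $\mu(f) \leq \nu(f)$ for every weak-$*$ continuous, mixture-affine, $E$-convex function $f$. See \S \ref{subsec:Strassen}.
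\end{corollary}

In other words, these functions detect when one tuple is the image of another under a factorizable channel. For arbitrary unital channels on matrix algebras, Kennedy and Skoufranis \cite{KS} gave a characterization by multivalued operator-valued convex functions.

We next turn to the displacement interpolation $X_t = (1-t)X + tY$ of an optimal coupling. It was shown in \cite[Theorem 1.5 and \S 4.3]{GJNS} that, for $s \in (0,1)$, the tuple $X_s$ generates $\Ws(X,Y)$ and is carried to each $X_t$ by a Lipschitz map. We show that these maps can be chosen to respect convergence in law.

\begin{definition} \label{def:map}
A \emph{trace polynomial map} is a finite sum $\sum_i c_i(Z)P_i(Z)$, where each $c_i$ is a scalar trace polynomial and each $P_i$ is an $m$-tuple of self-adjoint polynomials. A \emph{continuous tracial map} is a family of maps $T: H(\cA) \to H(\cA)$, compatible with embeddings, with the following property. For each $R$, some sequence of trace polynomial maps is bounded in operator norm on $D_R(\cA)$ and converges there to $T$ in $\norm{\cdot}_2$, uniformly in the point and in $\cA$.
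\end{definition}

\begin{theorem} \label{thm:transport}
Let $\mu,\nu \in \Sigma_m$. There exist continuous tracial maps $T_{t,s}$, for $s \in (0,1)$ and $t \in [0,1]$, such that:
\begin{enumerate}[(1)]
\item $X_t = T_{t,s}(X_s)$ for every optimal coupling $(\cA,X,Y)$ of $\mu$ and $\nu$.
\item $T_{t,s}$ is Lipschitz on every $H(\cA)$ with constant $\max(\frac{t}{s},\frac{1-t}{1-s})$.
\item $T_{s,s} = \id$, and $T_{u,t} \circ T_{t,s} = T_{u,s}$ for $s,t \in (0,1)$ and $u \in [0,1]$.
\end{enumerate}
See \S \ref{subsec:maps}.
\end{theorem}

These maps send matricial microstates to microstates, with Lipschitz constants independent of the matrix size. This leads to a free version of McCann's theorem. Here $\chi(X:Y)$ is the free entropy of $X$ in the presence of $Y$ \cite{VoiculescuFE3}, and $e^{-\infty} = 0$.

\begin{theorem} \label{thm:entropy}
Let $(\cA,X,Y)$ be an optimal coupling of two laws in $\Sigma_m$. On $(0,1)$, the function $t \mapsto \chi(X_t)$ is either identically $-\infty$, or finite with a locally Lipschitz derivative. The function $t \mapsto e^{\chi(X_t)/m}$ is concave on $(0,1)$, and hence so is $t \mapsto \chi(X_t)$. Moreover,
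\begin{equation} \label{eq:BM}
e^{\chi(X_t)/m} \geq (1-t)\, e^{\chi(X:Y)/m} + t\, e^{\chi(Y:X)/m} \qquad \text{for } t \in (0,1).
\end{equation}
See \S \ref{subsec:concavity}.
\end{theorem}

The entropies in the presence in \eqref{eq:BM} cannot in general be replaced by $\chi(X)$ and $\chi(Y)$; see \S \ref{subsec:endpoints}. The plan of the proof of Theorem \ref{thm:entropy} is the one used in \cite{JekelChron} for chronological types. It consists of an infinitesimal change of variables, a comparison of Laplacians at different times, and a separate argument at the endpoints. Theorem \ref{thm:duality} is what makes this plan available for $\chi$. Concavity of $e^{\chi/m}$ is the analog of the entropic curvature-dimension condition of Erbar, Kuwada, and Sturm \cite{EKS} with curvature $0$ and dimension $m$. For a free Brunn--Minkowski inequality in one variable, see Ledoux \cite{Ledoux}.

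\subsection{Organization}

\begin{itemize}
\item In \S \ref{subsec:classical}, we compare with the classical case and explain the idea of the construction.
\item In \S \ref{sec:background}, we collect the facts we need about couplings and Legendre transforms.
\item In \S \ref{sec:duality}, we prove the insertion theorem and deduce Theorem \ref{thm:duality} and Corollary \ref{cor:Strassen}.
\item In \S \ref{sec:displacement}, we prove Theorems \ref{thm:transport} and \ref{thm:entropy}.
\item In \S \ref{sec:sharp}, we use property (T) to prove Proposition \ref{prop:sharp}.
\item In \S \ref{sec:remarks}, we discuss the endpoints of the interpolation and a remaining question.
\end{itemize}

\subsection{Motivation from classical probability} \label{subsec:classical}

A natural optimal potential for $(\mu,\nu)$ is $h(X) = C(\lambda_X,\nu)$, which is convex and Lipschitz. For classical measures on a cube, the Wasserstein distance metrizes the weak-$*$ topology, so $h$ is weak-$*$ continuous. For non-commutative laws, $h$ is only upper semi-continuous. Any convex $f \geq h$ that agrees with $h$ at $\mu$ is also an optimal potential, so we look for a continuous one.

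The theorem of Kat\v{e}tov \cite{Katetov} and Tong \cite{Tong} inserts a continuous function between an upper semi-continuous $h$ and a lower semi-continuous $k \geq h$. This loses convexity, and passing to the convex envelope may lose continuity again. Instead, given convex $h < k$, we find convex functions
\[
h < k_1 \leq h_1 \leq k,
\]
with $k_1$ lower and $h_1$ upper semi-continuous. The pair $\frac12(h+h_1) < \frac12(k_1+k)$ has the same properties as $h < k$ and at most half the gap. Iterating gives a convex function that is semi-continuous in both directions. Urysohn-type theorems with a Lipschitz constraint in place of convexity were proved for topometric spaces by Ben Yaacov \cite{BenYaacov}.

\section{Background on couplings and Legendre transforms} \label{sec:background}

This section fixes notation and restates some of the convex analysis of \cite[\S 3]{GJNS} on a fixed operator-norm ball. We refer to \cite[\S 2]{GJNS} for conditional expectations, amalgamated free products, and the GNS construction. All tracial $\Ws$-algebras have separable predual.

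\subsection{Non-commutative laws and couplings}

Let $\cC_R$ be the universal unital $\mathrm{C}^*$-algebra generated by $m$ self-adjoint elements of norm at most $R$. Its tracial state space is $\Sigma_{m,R}$, which is convex, compact, and metrizable. Spaces of laws always carry the weak-$*$ topology. A function on such a space is \emph{mixture-convex} or \emph{mixture-concave} if it is convex or concave with respect to convex combinations of laws. We abbreviate $\phi(\lambda_X)$ to $\phi(X)$, and we write $\norm{X}_1 = \sum_j \tau(|X_j|)$ and $q(X) = \frac12 \norm{X}_2^2$.

\begin{lemma} \label{lem:C}
Let $R, R' > 0$ and $\nu \in \Sigma_{m,R}$.
\begin{enumerate}[(1)]
\item On $\Sigma_{m,R'} \times \Sigma_{m,R}$, the function $C$ is jointly upper semi-continuous and jointly mixture-concave, and $|C| \leq mRR'$.
\item For each bounded $X \in H(\cA)$, there exist $\cB \supseteq \cA$ and $Y \in D_R(\cB)$ such that $\lambda_Y = \nu$, $\ip{X,Y} = C(\lambda_X,\nu)$, and $E_{\cA}[Y] \in D_R(\Ws(X))$.
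\item On bounded tuples, $X \mapsto C(\lambda_X,\nu)$ is convex, is $R$-Lipschitz for $\norm{\cdot}_1$, and does not increase under conditional expectations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Semi-continuity is equivalent to the lower semi-continuity of $d_W^{(2)}$ \cite[Lemma 5.18]{GJNS}. Concavity follows by taking weighted direct sums of couplings. The bound is clear.

(2) Let $\cB$ be the free product of $\cA$ with the algebra of an optimal coupling, amalgamated over $\Ws(X)$. Freeness gives $E_{\cA}[Y] = E_{\Ws(X)}[Y]$.

(3) With $Y$ as in (2), every bounded $X' \in H(\cA)$ satisfies
\[
C(\lambda_{X'},\nu) \geq \ip{X',Y} = C(\lambda_X,\nu) + \ip{X'-X,E_{\cA}[Y]}.
\]
This proves convexity and the Lipschitz bound. If $X$ is a conditional expectation of $X'$, the last term vanishes.
\end{proof}

\subsection{Legendre transforms on an operator-norm ball}

Fix $R > 0$ and write $\Sigma = \Sigma_{m,R}$.

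\begin{definition}
For bounded $\phi: \Sigma \to \R$, define
\[
\phi^*(\mu) = \sup_{\nu \in \Sigma}\, [C(\mu,\nu) - \phi(\nu)] \qquad \text{for } \mu \in \Sigma_m.
\]
Unless another domain is specified, we regard $\phi^*$ as a function on $\Sigma$. Let $\cK$ be the set of functions on $\Sigma$ of the form $\phi^*$.
\end{definition}

This is the Legendre transform of \cite[\S 3.3]{GJNS}, applied to the extension of $\phi$ by $+\infty$. On bounded tuples, $\phi^*$ inherits the three properties in Lemma \ref{lem:C} (3). The transform reverses order and satisfies $(\phi+c)^* = \phi^* - c$, so it is a contraction in the uniform norm. Since $C$ is symmetric, $\phi^{**} \leq \phi$. It follows that $h \in \cK$ if and only if $h = h^{**}$, and that $\phi^{**}$ is the largest element of $\cK$ below $\phi$.

\begin{lemma} \label{lem:K}
The class $\cK$ contains $q$ and the functions $C(\cdot,\nu)$ for $\nu \in \Sigma$. It is closed under addition of constants, finite maxima, uniform limits, and convex combinations.
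\end{lemma}

\begin{proof}
We have $q^* = q$ on $\Sigma$. Also $C(\cdot,\nu) = \phi^*$, where $\phi$ is $0$ at $\nu$ and $2mR^2$ elsewhere. Next, $\max(\phi^*,\psi^*) = \min(\phi,\psi)^*$, and the equation $h = h^{**}$ is preserved by addition of constants and by uniform limits.

Let $h = (1-t)h_0 + th_1$ with $h_0,h_1 \in \cK$ and $t \in [0,1]$. Fix $X \in D_R(\cA)$ and $\epsilon > 0$. Using $h_i = h_i^{**}$ and applying Lemma \ref{lem:C} (2) twice, we find $\cB \supseteq \cA$ and $Y_0,Y_1 \in D_R(\cB)$ with $\ip{X,Y_i} - h_i^*(Y_i) \geq h_i(X) - \epsilon$. Put $Y = (1-t)Y_0 + tY_1$. By the convexity in Lemma \ref{lem:C} (3),
\[
h^*(Y) = \sup_{\rho \in \Sigma}\, [C(\lambda_Y,\rho) - h(\rho)] \leq (1-t)h_0^*(Y_0) + th_1^*(Y_1).
\]
Hence $h^{**}(X) \geq \ip{X,Y} - h^*(Y) \geq h(X) - \epsilon$, and so $h^{**} = h$.
\end{proof}

\section{Duality with continuous potentials} \label{sec:duality}

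In \S \ref{subsec:semicontinuity}, we show that the Legendre transform exchanges upper and lower semi-continuity within $\cK$. This gives the insertion theorem in \S \ref{subsec:insertion}. We deduce the duality in \S \ref{subsec:duality} and apply it to the convex order in \S \ref{subsec:Strassen}.

\subsection{Legendre transforms and semi-continuity} \label{subsec:semicontinuity}

The supremum defining $\phi^*(X)$ runs over all extensions of $\Ws(X)$, and compactness makes it upper semi-continuous. For $E$-convex functions no extension is needed, as observed in \cite[Remark 3.18]{GJNS}; the same principle underlies the large-$n$ limits in \cite{GJNP}. The supremum can then be computed on polynomials in $X$, which gives the opposite semi-continuity.

Let $\cP_{R'}$ be the set of $m$-tuples of self-adjoint polynomials whose entries have norm at most $R$ in $\cC_{R'}$.

\begin{lemma} \label{lem:exchange}
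Let $R' > 0$, and regard the transforms below as functions on $\Sigma_{m,R'}$.
\begin{enumerate}[(1)]
\item Let $\phi: \Sigma \to \R$ be bounded. If $\phi$ is lower semi-continuous, then $\phi^*$ is upper semi-continuous. If $\phi$ is mixture-convex, then $\phi^*$ is mixture-concave.
\item Let $h \in \cK$. For $X \in D_{R'}(\cA)$,
\begin{equation} \label{eq:polynomialsup}
h^*(X) = \sup_{Y \in D_R(\Ws(X))} [\ip{X,Y} - h(Y)] = \sup_{P \in \cP_{R'}} [\ip{X,P(X)} - h(P(X))].
\end{equation}
If $h$ is upper semi-continuous, then $h^*$ is lower semi-continuous. If $h$ is mixture-concave, then $h^*$ is mixture-convex.
\item If $h \in \cK$ is continuous, then so is $h^*$. If $h \in \cK$ is mixture-affine, then so is $h^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The supremum of a jointly upper semi-continuous function over a compact factor is upper semi-continuous. The supremum of a jointly concave function over a convex factor is concave. Apply these facts to $C(\mu,\nu) - \phi(\nu)$, using Lemma \ref{lem:C} (1).

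(2) Both suprema in \eqref{eq:polynomialsup} are at most $h^*(X)$. Conversely, given $\nu \in \Sigma$, take $Y$ as in Lemma \ref{lem:C} (2). Replacing $Y$ by $E_{\Ws(X)}[Y]$ preserves $\ip{X,Y}$ and does not increase $h(Y)$. This proves the first equality.

By the Kaplansky density theorem, the self-adjoint $R$-ball of $\mathrm{C}^*(X)$ is $\norm{\cdot}_2$-dense in that of $\Ws(X)$. Each of its elements lifts to a self-adjoint element of $\cC_{R'}$ of norm at most $R$, and this lift is a norm limit of self-adjoint polynomials with the same bound. Thus $\{P(X): P \in \cP_{R'}\}$ is dense in $D_R(\Ws(X))$. Since $h$ is Lipschitz, the second equality follows.

For fixed $P$, the maps $\lambda_X \mapsto \ip{X,P(X)}$ and $\lambda_X \mapsto \lambda_{P(X)}$ are continuous and affine. Hence \eqref{eq:polynomialsup} expresses $h^*$ as a supremum of lower semi-continuous functions when $h$ is upper semi-continuous, and of mixture-convex functions when $h$ is mixture-concave.

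(3) Combine (1) and (2).
\end{proof}

\subsection{An insertion theorem for $E$-convex functions} \label{subsec:insertion}

We treat two cases at once.

\begin{notation}
In the \emph{general case}, $\cF$ is the set of continuous functions $\Sigma \to \R$, $\cK^+$ is the set of upper semi-continuous elements of $\cK$, and $\cK^-$ is the set of lower semi-continuous elements of $\cK$. In the \emph{affine case}, we require in addition that elements of $\cF$ be mixture-affine, those of $\cK^+$ mixture-concave, and those of $\cK^-$ mixture-convex.
\end{notation}

In both cases, $\cK^+$ and $\cK^-$ are closed under addition of constants, convex combinations, and uniform limits. By Lemma \ref{lem:exchange}, the transform maps $\cF$ and $\cK^-$ into $\cK^+$, and it maps $\cK^+$ into $\cK^-$. Moreover, every element of $\cK^+$ is the pointwise infimum of its majorants in $\cF$. In the affine case, this is the standard consequence of the Hahn--Banach theorem for upper semi-continuous concave functions on a compact convex set \cite[\S I.1]{Alfsen}.

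\begin{lemma} \label{lem:interlace}
In either case, let $h \in \cK^+$ and $k \in \cK^-$ satisfy $h < k$ at every point. Then there exist $k_1 \in \cK^-$ and $h_1 \in \cK^+$ with $h < k_1 \leq h_1 \leq k$.
\end{lemma}

\begin{proof}
For $P \in \cP_R$ and $\psi \in \cF$ with $\psi \geq k^*$, define
\[
\ell_{P,\psi}(X) = \ip{X,P(X)} - \psi(P(X)).
\]
Then $\ell_{P,\psi} \in \cF$ and $\ell_{P,\psi} \leq \psi^* \leq k^{**} = k$. Since $k^* \in \cK^+$, it is the infimum of these functions $\psi$. Applying \eqref{eq:polynomialsup} to $k^*$ gives
\[
\sup_{P,\psi} \ell_{P,\psi} = k^{**} = k > h.
\]
Each $\ell_{P,\psi} - h$ is lower semi-continuous. By compactness, there are $\delta > 0$ and finitely many $\ell_i = \ell_{P_i,\psi_i}$, $i = 1,\dots,n$, with $\max_i \ell_i \geq h + \delta$.

In the general case, put $\phi = \max_i \ell_i$ and $h_1 = \max_i \psi_i^*$.

In the affine case, each $\ell_i - h$ is mixture-convex. Therefore the set
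\[
\{y \in \R^n : \text{there exists } \rho \in \Sigma \text{ with } y_i \geq \ell_i(\rho) - h(\rho) \text{ for all } i\}
\]
is convex, and it is disjoint from $(-\infty,\delta)^n$. A separating linear functional has non-negative coefficients. Normalizing it, we obtain a probability vector $(t_i)$ with $\sum_i t_i\ell_i \geq h + \delta$. Put $\phi = \sum_i t_i \ell_i$ and $h_1 = \sum_i t_i\psi_i^*$.

In both cases, $\phi \in \cF$, $h_1 \in \cK^+$, and $h + \delta \leq \phi \leq h_1 \leq k$. Let $k_1 = \phi^{**}$, which lies in $\cK^-$. Since $h + \delta \in \cK$, we have $h + \delta \leq k_1 \leq \phi \leq h_1$.
\end{proof}

\begin{theorem} \label{thm:insertion}
Let $h \in \cK$ be upper semi-continuous, let $k: \Sigma \to \R$ be bounded and lower semi-continuous, and suppose that $h \leq k$.
\begin{enumerate}[(1)]
\item There exists a continuous $f \in \cK$ with $h \leq f \leq k$.
\item If $h$ is mixture-concave and $k$ is mixture-convex, then for every $\epsilon > 0$ there exists a continuous mixture-affine $f \in \cK$ with $h \leq f \leq k + \epsilon$.
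\end{enumerate}
\end{theorem}

\begin{proof}
We first show in both cases that some $f \in \cK^+ \cap \cK^-$ satisfies $h \leq f \leq k + \epsilon$. Set $h^{(0)} = h$ and $k^{(0)} = k^{**} + \epsilon$. Then $k^{(0)} \in \cK^-$ by Lemma \ref{lem:exchange}, and $h^{(0)} < k^{(0)} \leq k + \epsilon$. Given $h^{(n)} \in \cK^+$ and $k^{(n)} \in \cK^-$ with $h^{(n)} < k^{(n)}$, take $k_1$ and $h_1$ from Lemma \ref{lem:interlace} and set
\[
h^{(n+1)} = \tfrac12(h^{(n)} + h_1) \in \cK^+, \qquad k^{(n+1)} = \tfrac12(k_1 + k^{(n)}) \in \cK^-.
\]
The inequalities $h^{(n)} < k_1 \leq h_1 \leq k^{(n)}$ imply
\[
h^{(n)} \leq h^{(n+1)} < k^{(n+1)} \leq k^{(n)}, \qquad k^{(n+1)} - h^{(n+1)} \leq \tfrac12(k^{(n)} - h^{(n)}).
\]
The two sequences therefore converge uniformly to a common limit $f \in \cK^+ \cap \cK^-$. This proves (2), and it proves (1) up to an arbitrarily small error.

To remove the error in (1), we construct continuous $f_n \in \cK$ with $h \leq f_n \leq k + 2^{-n}$. The first part supplies $f_0$. Given $f_n$, we have
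\[
\max(h, f_n - 2^{-n}) \leq \min(k,f_n).
\]
The left side is an upper semi-continuous element of $\cK$, and the right side is bounded and lower semi-continuous. The first part, with $\epsilon = 2^{-n-1}$, gives a continuous $f_{n+1} \in \cK$ such that $h \leq f_{n+1} \leq k + 2^{-n-1}$ and $|f_{n+1} - f_n| \leq 2^{-n}$. The uniform limit of $(f_n)$ is the required function.
\end{proof}

\subsection{A continuous Monge--Kantorovich duality} \label{subsec:duality}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
Choose $R$ with $\mu,\nu \in \Sigma = \Sigma_{m,R}$. By Lemmas \ref{lem:C} and \ref{lem:K}, the function $h = C(\cdot,\nu)$ belongs to $\cK$ and is upper semi-continuous and mixture-concave.

We first construct the potentials on $\Sigma$. For (1), let $k$ equal $C(\mu,\nu)$ at $\mu$ and $mR^2$ elsewhere. This is a lower semi-continuous majorant of $h$. Theorem \ref{thm:insertion} (1) gives a continuous $f_0 \in \cK$ with $f_0 \geq h$ and $f_0(\mu) = C(\mu,\nu)$. For (2), choose a continuous mixture-affine $k \geq h$ with $k(\mu) \leq C(\mu,\nu) + \epsilon/2$. Theorem \ref{thm:insertion} (2) gives a continuous mixture-affine $f_0 \in \cK$ with $f_0 \geq h$ and $f_0(\mu) \leq C(\mu,\nu) + \epsilon$. In either case, let $g_0 = f_0^*$. Then $g_0(\nu) \leq 0$ because $f_0 \geq h$, and
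\begin{equation} \label{eq:localadmissible}
f_0(X) + g_0(Y) \geq \ip{X,Y} \qquad \text{for } X,Y \in D_R(\cA).
\end{equation}

Next we extend the potentials beyond the ball by adding a convex penalty, as in \cite{JekelTypes}. The transforms $g_0^*$ and $f_0^*$ are defined on all of $\Sigma_m$, and they restrict to $f_0$ and $g_0$ on $\Sigma$. Being $R$-Lipschitz for $\norm{\cdot}_1$, they extend to real-valued $E$-convex functions on the spaces $H(\cA)$. By Lemma \ref{lem:exchange} (3), they are weak-$*$ continuous, and in case (2) they are also mixture-affine. Let $\kappa(x) = \max(|x| - R,0)$ and
\[
w(X) = \sum_{j=1}^m \tau\bigl(2R\,\kappa(X_j) + \tfrac12 \kappa(X_j)^2\bigr).
\]
The function $w$ is $\norm{\cdot}_2$-continuous because $\kappa$ is Lipschitz. It is $E$-convex by Jensen's trace inequality, because $2R\kappa + \frac12\kappa^2$ is convex. It is also weak-$*$ continuous and mixture-affine, and it vanishes on $D_R(\cA)$. Set
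\[
f = g_0^* + w, \qquad g = f_0^* + w.
\]

By continuity, it is enough to check admissibility for bounded $X$ and $Y$. Write $X = X' + X''$, where $X'$ is obtained by truncating each coordinate to $[-R,R]$, and similarly $Y = Y' + Y''$. Then $w(X) = 2R\norm{X''}_1 + q(X'')$, and \eqref{eq:localadmissible} gives
\[
\ip{X,Y} \leq f_0(X') + g_0(Y') + R\norm{X''}_1 + R\norm{Y''}_1 + q(X'') + q(Y'').
\]
Since $f_0(X') \leq g_0^*(X) + R\norm{X''}_1$ and $g_0(Y') \leq f_0^*(Y) + R\norm{Y''}_1$, the right side is at most $f(X) + g(Y)$. Hence $(f,g)$ is admissible, and
\[
C(\mu,\nu) \leq \mu(f) + \nu(g) = f_0(\mu) + g_0(\nu) \leq f_0(\mu).
\]
This proves (1) and (2).

For (3), let $(f_n,g_n)$ be the pair constructed for (2) with $\epsilon = 1/n$. After adding opposite constants, we may assume that $\mu(f_n) = 0$, so that $\nu(g_n) \to C(\mu,\nu)$. The functions $f_n - w$ and $g_n - w$ are $R$-Lipschitz for $\norm{\cdot}_1$, and any $\cA$ has an extension containing tuples with laws $\mu$ and $\nu$. Both sequences are therefore pointwise bounded. Their pointwise limits along a free ultrafilter retain the Lipschitz bounds, $E$-convexity, mixture-affinity, and admissibility, and they attain $C(\mu,\nu)$.
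\end{proof}

\subsection{A characterization of the convex order} \label{subsec:Strassen}

\begin{proof}[Proof of Corollary \ref{cor:Strassen}]
Necessity follows from the definition of $E$-convexity. Conversely, the stated inequalities and Theorem \ref{thm:duality} (2) imply that $C(\mu,\rho) \leq C(\nu,\rho)$ for all $\rho \in \Sigma_m$.

Let $(\cA,X)$ and $(\cB,Y)$ be the GNS realizations of $\mu$ and $\nu$. A map $\cB \to \cA$ is \emph{factorizable} if it has the form $E_{\cA}|_{\cB}$ for some embeddings of $\cA$ and $\cB$ into a common tracial $\Ws$-algebra. These maps are contractions and form a convex, pointwise weak-$*$ closed set \cite[Proposition 5.3]{GJNS}. Hence $K = \{\Phi(Y): \Phi \text{ factorizable}\}$ is convex and weakly compact in $H(\cA)$. For bounded $Z \in H(\cA)$,
\[
\ip{X,Z} \leq C(\mu,\lambda_Z) \leq C(\nu,\lambda_Z) = \sup_{V \in K} \ip{V,Z},
\]
where the equality is \cite[Observation 5.5]{GJNS}. By density, $\ip{X,Z} \leq \sup_{V \in K}\ip{V,Z}$ for all $Z \in H(\cA)$. The Hahn--Banach theorem gives $X \in K$, as required.
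\end{proof}

\section{The displacement interpolation} \label{sec:displacement}

We construct the transport maps in \S \ref{subsec:maps}, estimate their effect on free entropy in \S \ref{subsec:change}, and prove Theorem \ref{thm:entropy} in \S \ref{subsec:concavity}. Throughout, $\mu,\nu \in \Sigma = \Sigma_{m,R}$, and $f_0,g_0 \in \cK$ are the continuous functions from the proof of Theorem \ref{thm:duality} (1). Thus \eqref{eq:localadmissible} holds, with equality for each optimal coupling of $\mu$ and $\nu$.

\subsection{Continuous transport maps} \label{subsec:maps}

The Hilbert space part of the following argument is Minty's parametrization of a monotone graph \cite{Minty}; compare \cite[\S 4.3]{GJNS}. The new point is the approximation by trace polynomials.

\begin{proof}[Proof of Theorem \ref{thm:transport}]
For $s \in (0,1)$, let $\theta_s = (1-s)g_0 + sq$, a continuous element of $\cK$. For $Z \in H(\cA)$, the function $J_Z(B) = \ip{Z,B} - \theta_s(B)$ is continuous and $s$-strongly concave on the closed bounded convex set $D_R(\cA)$. It therefore has a unique maximizer $Q_s(Z)$, and its maximum value $u_s(Z)$ satisfies
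\begin{equation} \label{eq:strong}
u_s(Z) - J_Z(B) \geq \frac{s}{2}\norm{B - Q_s(Z)}_2^2 \qquad \text{for } B \in D_R(\cA).
\end{equation}
Conditioning $B$ onto $\Ws(Z)$ does not decrease $J_Z(B)$. Hence $Q_s(Z) \in D_R(\Ws(Z))$, and $Q_s$ is compatible with embeddings. By \eqref{eq:polynomialsup}, $u_s = \theta_s^*$ on bounded tuples, so $u_s$ is weak-$*$ continuous by Lemma \ref{lem:exchange} (3).

Fix $R'$ and $\epsilon > 0$. The sets
\[
\cO_P = \{\lambda_Z \in \Sigma_{m,R'} : u_s(Z) - J_Z(P(Z)) < s\epsilon^2/2\}, \qquad P \in \cP_{R'},
\]
are open, and they cover $\Sigma_{m,R'}$ by \eqref{eq:polynomialsup}. If $\lambda_Z \in \cO_P$, then $\norm{P(Z) - Q_s(Z)}_2 < \epsilon$ by \eqref{eq:strong}. Take a finite subcover $(\cO_{P_i})$ and a subordinate partition of unity $(c_i)$. For every $Z \in D_{R'}(\cA)$, the tuple $\sum_i c_i(\lambda_Z)P_i(Z)$ is bounded by $R$ and lies within $\epsilon$ of $Q_s(Z)$. Approximating the $c_i$ by scalar trace polynomials gives a trace polynomial map that is bounded by $R+1$ and lies within $2\epsilon$ of $Q_s$. Thus $Q_s$ is a continuous tracial map, and so are
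\begin{equation} \label{eq:velocity}
v_s(Z) = \frac{Q_s(Z) - Z}{1-s}, \qquad T_{t,s}(Z) = Z + (t-s)v_s(Z).
\end{equation}

Let $\cG(\cA)$ be the set of pairs $(A,B) \in H(\cA) \times D_R(\cA)$ such that
\[
g_0(B') \geq g_0(B) + \ip{A,B'-B} \qquad \text{for all } B' \in D_R(\cA).
\]
The first-order condition for maximizing $J_Z$ says that $B = Q_s(Z)$ if and only if $Z = (1-s)A + sB$ with $(A,B) \in \cG(\cA)$. So each $Z$ has a unique representation of this form, and then
\[
v_s(Z) = B - A, \qquad T_{t,s}(Z) = (1-t)A + tB.
\]
This proves (3). An optimal coupling $(X,Y)$ gives equality in \eqref{eq:localadmissible} and hence belongs to $\cG(\cA)$, which proves (1). Finally, if $(a,b)$ is the difference of two elements of $\cG(\cA)$, then $\ip{a,b} \geq 0$. Comparing the expansions of $\norm{(1-t)a + tb}_2^2$ and $\norm{(1-s)a + sb}_2^2$ term by term proves (2).
\end{proof}

We need two more properties of the velocity field $v_s$. For the rest of this section, fix an optimal coupling $(\cA,X,Y)$ and write $L_s = 1/\min(s,1-s)$.

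\begin{lemma} \label{lem:HopfLax}
The map $v_s$ is $L_s$-Lipschitz, and it is the gradient of $U_s = (u_s - q)/(1-s)$. For $0 < s < t < 1$,
\begin{equation} \label{eq:HopfLax}
U_t(Z') - U_s(Z) \leq \frac{\norm{Z'-Z}_2^2}{2(t-s)},
\end{equation}
with equality when $Z = X_s$ and $Z' = X_t$.
\end{lemma}

\begin{proof}
If $\ip{a,b} \geq 0$, then $\norm{b-a}_2^2 \leq \norm{a}_2^2 + \norm{b}_2^2 \leq L_s^2\norm{(1-s)a + sb}_2^2$. This gives the Lipschitz bound. The convex function $u_s$ has the subgradient $Q_s(Z)$ at $Z$, and $Q_s$ is $\norm{\cdot}_2$-continuous. Hence $\nabla u_s = Q_s$ and $\nabla U_s = v_s$. Completing the square,
\[
U_s(Z) = \max_{B \in D_R(\cA)} \left[ q(B) - g_0(B) - \frac{\norm{Z-B}_2^2}{2(1-s)} \right].
\]
So \eqref{eq:HopfLax} follows from the inequality
\[
\frac{\norm{Z-B}_2^2}{1-s} \leq \frac{\norm{Z-Z'}_2^2}{t-s} + \frac{\norm{Z'-B}_2^2}{1-t}.
\]
Since $Q_s(X_s) = Y$, we have $U_s(X_s) = q(Y) - g_0(Y) - (1-s)q(Y-X)$, and likewise at time $t$. This gives the equality case.
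\end{proof}

\subsection{An infinitesimal change of variables for free entropy} \label{subsec:change}

Equip $M_N = M_N(\C)$ with its normalized trace, so that $H(M_N)$ is a Euclidean space of dimension $mN^2$. For measurable sets $E_N \subseteq H(M_N)$, put
\[
\rate(E_N) = \limsup_{N \to \infty}\, \bigl(N^{-2}\log\vol E_N + m\log N\bigr).
\]
For an open set $\cO \subseteq \Sigma_{m,R'}$, let $\Gamma_N(\cO) = \{A \in D_{R'}(M_N): \lambda_A \in \cO\}$. The microstates free entropy \cite{VoiculescuFE2} is defined by
\[
\chi_{R'}(Z) = \inf_{\cO \ni \lambda_Z} \rate(\Gamma_N(\cO)), \qquad \chi(Z) = \sup_{R'} \chi_{R'}(Z) \in [-\infty,\infty),
\]
where $\chi_{R'}$ increases with $R'$. The entropy in the presence $\chi(X:Y)$ \cite{VoiculescuFE3} is defined in the same way from the sets $\pr_1\Gamma_N(\cO)$. Here $\cO$ is a neighborhood of $\lambda_{(X,Y)}$ in $\Sigma_{2m,R'}$, and $\pr_1$ is the projection onto the first $m$ matrices.

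Enlarge $\cA$ so that it contains a standard free semicircular $m$-tuple $S$ that is free from $(X,Y)$. For $r > 0$, define
\[
\delta_s(r) = r^{-1}\ip{v_s(X_s + rS),S}.
\]
This is a regularized divergence of $v_s$ at $X_s$. Since $\ip{v_s(X_s),S} = 0$ and $\norm{S}_2^2 = m$, we have $|\delta_s(r)| \leq mL_s$.

\begin{lemma} \label{lem:change}
If $s,t \in (0,1)$ and $|t-s|L_s \leq 1/2$, then
\[
\chi(X_t) \geq \chi(X_s) + \limsup_{r \to 0^+}\, [(t-s)\delta_s(r)] - mL_s^2(t-s)^2.
\]
\end{lemma}

\begin{proof}
Write $v = v_s$, $L = L_s$, and $\sigma = t-s$. Let $G$ be a GUE $m$-tuple, that is, a centered Gaussian vector in $H(M_N)$ with covariance $N^{-2}I$. Define smooth maps on $H(M_N)$ by
\[
v_{N,r}(A) = \mathbb{E}\, v(A + rG), \qquad \Phi_{N,r}(A) = A + \sigma v_{N,r}(A).
\]
The map $v_{N,r}$ is $L$-Lipschitz, so $\Phi_{N,r}$ is injective. We have $\log|1+z| \geq \operatorname{Re} z - |z|^2$ for $|z| \leq 1/2$. Applying this to the eigenvalues of $\sigma Dv_{N,r}(A)$ gives
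\begin{equation} \label{eq:Jacobian}
N^{-2}\log|\det D\Phi_{N,r}(A)| \geq \sigma N^{-2}\Div v_{N,r}(A) - mL^2\sigma^2.
\end{equation}
Differentiating the Gaussian kernel gives
\begin{equation} \label{eq:divergence}
N^{-2}\Div v_{N,r}(A) = r^{-1}\,\mathbb{E}\ip{v(A+rG),G}.
\end{equation}

Fix $R' \geq R$. We claim that, for each $r > 0$ and $\epsilon > 0$, there is a neighborhood $\cO$ of $\lambda_{X_s}$ in $\Sigma_{m,R'}$ such that \eqref{eq:divergence} is within $\epsilon$ of $\delta_s(r)$ for all large $N$ and all $A \in \Gamma_N(\cO)$. It suffices to prove convergence along any sequence $A_n \in D_{R'}(M_{N_n})$ with $N_n \to \infty$ and $\lambda_{A_n} \to \lambda_{X_s}$. By asymptotic freeness \cite[Theorem 5.4.5]{AGZ}, the law of $(A_n,G)$ converges in probability to that of $(X_s,S)$. Also, $G$ is bounded by $3$ in operator norm with probability tending to $1$. Because $v$ is a continuous tracial map, $\ip{v(A+rG),G}$ is a continuous function of the joint law of $(A,G)$ on each operator-norm ball. Hence $\ip{v(A_n+rG),G} \to r\delta_s(r)$ in probability. These random variables are bounded by a constant times $1 + \norm{G}_2^2$, so they are uniformly integrable. The claim follows.

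Now let $R'' = R' + |\sigma|(R+R')/(1-s)$. Since $Q_s$ takes values in $D_R$ and $\mathbb{E}\,G = 0$, formula \eqref{eq:velocity} shows that both $\Phi_{N,r}$ and $T_{t,s}$ map $D_{R'}(M_N)$ into $D_{R''}(M_N)$. Moreover,
\[
\norm{\Phi_{N,r}(A) - T_{t,s}(A)}_2 \leq |\sigma| L r\sqrt{m}.
\]
Let $\cO''$ be a neighborhood of $\lambda_{X_t}$ in $\Sigma_{m,R''}$. Each moment is $\norm{\cdot}_2$-Lipschitz on operator-norm balls, and $\lambda_{T_{t,s}(A)}$ depends continuously on $\lambda_A$ by Definition \ref{def:map}. So there are $r_0 > 0$ and a neighborhood $\cO'$ of $\lambda_{X_s}$ such that $\Phi_{N,r}(\Gamma_N(\cO')) \subseteq \Gamma_N(\cO'')$ for all $N$ and all $r < r_0$.

Given $r < r_0$ and $\epsilon > 0$, choose $\cO \subseteq \cO'$ as in the claim. The change of variables formula and \eqref{eq:Jacobian} give
\[
\rate(\Gamma_N(\cO'')) \geq \rate\bigl(\Phi_{N,r}(\Gamma_N(\cO))\bigr) \geq \chi_{R'}(X_s) + \sigma\delta_s(r) - \epsilon - mL^2\sigma^2.
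\]
Let $\epsilon \to 0$ and take the upper limit as $r \to 0$. Then take the infimum over $\cO''$ and the supremum over $R'$.
\end{proof}

\subsection{Concavity of free entropy} \label{subsec:concavity}

The endpoints are handled by the following estimate. For the analogous bound for types, see \cite[Theorem 1.1]{JekelInfo}.

\begin{lemma} \label{lem:endpoint}
For $a \in (0,1)$, we have $\chi(X_{a/2}) \geq \chi(X:Y) + m\log(1-a)$.
\end{lemma}

\begin{proof}
Let $d = d_W^{(2)}(\mu,\nu)$. We first show that any pair $(X',Z)$ with $\lambda_{X'} = \mu$, $\lambda_Z = \lambda_{X_{1/2}}$, and $\norm{X'-Z}_2 \leq d/2$ has the same joint law as $(X,X_{1/2})$. Indeed, $Y' = T_{1,1/2}(Z)$ has law $\nu$ and satisfies $\norm{Z-Y'}_2 = d/2$. Thus $(X',Y')$ is an optimal coupling, and equality in the triangle inequality forces $Z = (X'+Y')/2$. By Theorem \ref{thm:transport} (1), $X' = T_{0,1/2}(Z)$, which determines the joint law.

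Fix $R' \geq R$ and a metric $\varrho$ for $\Sigma_{m,R'}$. For $\eta > 0$, let $K_N$ be the compact set of $Z \in D_{R'}(M_N)$ with $\varrho(\lambda_Z,\lambda_{X_{1/2}}) \leq \eta$. Let $\Omega_N$ be the compact set of pairs $(A,Z) \in D_{R'}(M_N) \times K_N$ such that
\[
\varrho(\lambda_A,\mu) \leq \eta, \qquad \norm{A-Z}_2 = \operatorname{dist}(A,K_N) \leq d/2 + \eta.
\]
Put $E_N = \{(1-a)A + aZ : (A,Z) \in \Omega_N\}$.

By compactness of $\Sigma_{2m,R'}$ and the first paragraph, the laws of the pairs in $\Omega_N$ approach $\lambda_{(X,X_{1/2})}$ as $\eta \to 0$, uniformly in $N$. Given a neighborhood $\cO'$ of $\lambda_{X_{a/2}}$, we can therefore fix $\eta$ so that $E_N \subseteq \Gamma_N(\cO')$ for all $N$.

Next let $\cO$ be a small enough neighborhood of $\lambda_{(X,Y)}$. Then each $(A,B) \in \Gamma_N(\cO)$ satisfies $\varrho(\lambda_A,\mu) \leq \eta$, and $(A+B)/2$ is a point of $K_N$ within $d/2 + \eta$ of $A$. Thus $\pr_1\Gamma_N(\cO) \subseteq \pr_1\Omega_N$.

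For $(A,Z),(A',Z') \in \Omega_N$, the nearest-point property gives $\ip{A-A',Z-Z'} \geq 0$, and hence
\[
\norm{(1-a)(A-A') + a(Z-Z')}_2 \geq (1-a)\norm{A-A'}_2.
\]
So $\pr_1\Omega_N$ is the image of $E_N$ under a $(1-a)^{-1}$-Lipschitz map. It follows that
\[
\vol\Gamma_N(\cO') \geq \vol E_N \geq (1-a)^{mN^2}\vol\pr_1\Gamma_N(\cO).
\]
Taking rates, then the infimum over $\cO'$ and the supremum over $R'$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Write $F(t) = \chi(X_t)$. On a compact subinterval of $(0,1)$, the constants $L_s$ are bounded by some $L$. There Lemma \ref{lem:change} gives $F(t) \geq F(s) - 2mL|t-s|$ whenever $|t-s| \leq 1/(2L)$. Hence $F$ is either identically $-\infty$ on $(0,1)$, or finite and locally Lipschitz. Concavity of $e^{F/m}$ is trivial in the first case, so assume the second.

Let $I$ be the set of points where $F$ is differentiable; it has full measure. For $s \in I$, divide the inequality of Lemma \ref{lem:change} by $|t-s|$ and let $t$ tend to $s$ from each side. This gives $\limsup_{r \to 0}\delta_s(r) \leq F'(s) \leq \liminf_{r \to 0}\delta_s(r)$. Since $\nabla U_s = v_s$, we obtain
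\begin{equation} \label{eq:secondorder}
U_s(X_s + rS) - U_s(X_s) = \int_0^r x\,\delta_s(x)\,dx = \frac{r^2}{2}F'(s) + o(r^2).
\end{equation}

Let $s < t$ be in $I$ and let $b > 0$. Apply \eqref{eq:HopfLax} to $Z = X_s + rS$ and $Z' = X_t + brS$, for which
\[
\norm{Z'-Z}_2^2 = \norm{X_t - X_s}_2^2 + m(b-1)^2r^2.
\]
Subtract the equality case of \eqref{eq:HopfLax}, divide by $r^2/2$, and let $r \to 0$. By \eqref{eq:secondorder},
\begin{equation} \label{eq:twotimes}
b^2F'(t) - F'(s) \leq \frac{m(b-1)^2}{t-s}.
\end{equation}

Taking $b = 1$ shows that $F'(t) \leq F'(s)$. On the other hand, for nearby $s < t$ in $I$, adding the inequalities of Lemma \ref{lem:change} for $(s,t)$ and $(t,s)$ gives
\[
F'(s) - F'(t) \leq m(L_s^2 + L_t^2)(t-s).
\]
So $F'|_I$ extends to a locally Lipschitz function on $(0,1)$. As $F$ is locally absolutely continuous, it is differentiable everywhere with this derivative.

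At a point $s$ where $F''$ exists, put $b = 1 + c(t-s)$ in \eqref{eq:twotimes}, divide by $t-s$, and let $t \downarrow s$. The result is $F''(s) + 2cF'(s) \leq mc^2$ for every $c \in \R$. The choice $c = F'(s)/m$ yields
\[
F'' + \frac{1}{m}(F')^2 \leq 0 \quad \text{almost everywhere}.
\]
Thus the locally Lipschitz function $(e^{F/m})'$ is non-increasing, and $e^{F/m}$ is concave.

Finally, in both cases, Lemma \ref{lem:endpoint} gives $\liminf_{t \downarrow 0}F(t) \geq \chi(X:Y)$. Exchanging $X$ and $Y$ gives $\liminf_{t \uparrow 1}F(t) \geq \chi(Y:X)$. Together with concavity, these bounds prove \eqref{eq:BM}.
\end{proof}

\section{Optimal couplings and property (T)} \label{sec:sharp}

We now prove Proposition \ref{prop:sharp}. As in \cite[\S 5.5]{GJNS}, property (T) supplies laws that are close in the weak-$*$ topology but far apart in Wasserstein distance. We translate these laws in alternating directions, which forces any optimal mixture-affine potential to oscillate.

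\subsection{A spectral gap for two generators}

Let $\Lambda = \mathrm{SL}_3(\mathbb{Z})$, and let $y_1,\dots,y_d \in \C[\Lambda]$ be the real and imaginary parts of a finite generating set. In $\mathfrak{A} = M_d \otimes \C[\Lambda]$, define self-adjoint elements
\[
x_1 = \sum_{i=1}^d i\, e_{i,i} \otimes 1, \qquad x_2 = \sum_{i=1}^d e_{i,i} \otimes y_i + \sum_{i=1}^{d-1}(e_{i,i+1} + e_{i+1,i}) \otimes 1,
\]
and put $x_j = 0$ for $2 < j \leq m$. The elements $e_{i,i} \otimes 1$ are polynomials in $x_1$. Multiplying $x_2$ by them on both sides recovers its entries. Hence $x = (x_1,\dots,x_m)$ generates $\mathfrak{A}$ as a unital algebra.

\begin{lemma} \label{lem:gap}
There exists $\delta > 0$ with the following property. Let $\alpha$ and $\beta$ be unital $*$-homomorphisms from $\mathfrak{A}$ into a tracial $\Ws$-algebra $\cB$. For $\xi \in L^2(\cB)$, put $K_j\xi = \alpha(x_j)\xi - \xi\beta(x_j)$ and $K\xi = (K_1\xi,\dots,K_m\xi)$. Then $\norm{K\xi}_2 \geq \delta\norm{\xi}_2$ whenever $\xi \perp \ker K$.
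\end{lemma}

\begin{proof}
Let $\Lambda'$ be the product of the group of $d \times d$ signed permutation matrices with $\Lambda$. It is a group of unitaries spanning $\mathfrak{A}$, and it has property (T) because $\Lambda$ does \cite[Chapter 1]{BHV}. The invariant vectors of the representation $\gamma \cdot \xi = \alpha(\gamma)\xi\beta(\gamma)^*$ form exactly $\ker K$. Fix generators $\gamma_1,\dots,\gamma_l$ of $\Lambda'$. Property (T) gives $c_1 > 0$ such that $\max_i\norm{\gamma_i \cdot \xi - \xi}_2 \geq c_1\norm{\xi}_2$ for $\xi \perp \ker K$. Each $\gamma_i$ is a polynomial in $x$, so the Leibniz rule gives $\norm{\gamma_i \cdot \xi - \xi}_2 \leq c_2\norm{K\xi}_2$. Neither constant depends on $\alpha$ or $\beta$, and we take $\delta = c_1/c_2$.
\end{proof}

\subsection{Failure of attainment for continuous mixture-affine potentials}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
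Since $\Lambda$ is infinite and residually finite, $\mathfrak{A}$ has a sequence $(\pi_n)_{n \geq 1}$ of pairwise inequivalent finite-dimensional irreducible $*$-representations. The tuples $W_n = \pi_n(x)$ are uniformly bounded. After passing to a subsequence, we may assume that $\lambda_{W_n}$ converges. Let $e = (1,0,\dots,0)$, $\eta = \delta/4$, and $t_n = (-1)^n\eta$, and define
\[
\mu = \sum_{n \geq 1}\sum_{s = \pm\eta} 2^{-n-1}\lambda_{W_n + se}, \qquad \nu = \sum_{n \geq 1} 2^{-n}\lambda_{W_n + t_ne}.
\]
We claim that the weighted direct sum of the pairs $(W_n + se, W_n + t_ne)$ is an optimal coupling.

The irreducible tuples $W_n + se$ are pairwise inequivalent, since the spectrum of the first coordinate determines $s$. Their direct sum therefore generates the direct sum of the corresponding matrix algebras. Consequently, in any coupling $(\cB,X,Y)$ of $\mu$ and $\nu$, we can write
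\[
X = \alpha(x) + \sum_{n,s} s\,p_{n,s}\,e, \qquad Y = \beta(x) + \sum_k t_k\,r_k\,e.
\]
Here $p_{n,s}$ and $r_k$ are the minimal central projections of $\Ws(X)$ and $\Ws(Y)$. The homomorphisms $\alpha$ and $\beta$ are given by $\pi_n$ and $\pi_k$ on the corresponding summands.

Fix $n$, $s$, and $k$. Put $\xi = p_{n,s}r_k$ and $c = s - t_k$, so that $|c| \leq 2\eta$ and
\[
p_{n,s}(X-Y)r_k = K\xi + c\,\xi e.
\]
Write $\xi = \xi_0 + \xi_1$ with $\xi_0 \in \ker K$ and $\xi_1 \perp \ker K$. The $K_j$ are self-adjoint, so their ranges are orthogonal to $\ker K$. By Lemma \ref{lem:gap} and the equality $\delta - 2\eta = 2\eta$,
\[
\norm{K\xi + c\,\xi e}_2^2 = c^2\norm{\xi_0}_2^2 + \norm{K\xi_1 + c\,\xi_1e}_2^2 \geq c^2\norm{\xi_0}_2^2 + 4\eta^2\norm{\xi_1}_2^2.
\]
The $K_j$ commute with left multiplication by $p_{n,s}$ and right multiplication by $r_k$, so $\xi_0 = p_{n,s}\xi_0r_k$. If $n \neq k$, choose $z \in \mathfrak{A}$ with $\pi_n(z) = 1$ and $\pi_k(z) = 0$. Then $\xi_0 = \alpha(z)\xi_0 = \xi_0\beta(z) = 0$. So whether or not $n = k$, the last display is at least $(s-t_n)^2\norm{\xi}_2^2$. Summing over the indices,
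\[
\norm{X-Y}_2^2 \geq \sum_{n,s,k}(s-t_n)^2\,\tau(p_{n,s}r_k) = \sum_{n,s}2^{-n-1}(s-t_n)^2.
\]
The right side is the cost of the direct sum coupling, which proves the claim.

Suppose that $(f,g)$ is admissible, weak-$*$ continuous, and mixture-affine, and that $\mu(f) + \nu(g) = C(\mu,\nu)$. Continuous affine functions respect countable convex combinations. Equality must therefore hold in each summand of the optimal coupling:
\[
f(W_n + se) + g(W_n + t_ne) = \ip{W_n + se, W_n + t_ne}.
\]
Subtracting the equations for $s = \eta$ and $s = -\eta$ gives
\[
f(W_n + \eta e) - f(W_n - \eta e) = \eta(d+1) + 2(-1)^n\eta^2.
\]
The left side converges by weak-$*$ continuity, and the right side does not. This is a contradiction.
\end{proof}

\section{Further remarks} \label{sec:remarks}

\subsection{Free entropy at the endpoints} \label{subsec:endpoints}

If $\Ws(X) = \Ws(Y)$, then $\chi(X:Y) = \chi(X)$ and $\chi(Y:X) = \chi(Y)$ by \cite[\S 1]{VoiculescuFE3}. In that case Theorem \ref{thm:entropy} gives concavity of $e^{\chi(X_t)/m}$ on the closed interval $[0,1]$.

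In general, concavity on $[0,1]$ is false. By \cite[Proposition 6.3]{GJNS}, there are two laws of finite free entropy with no Connes-embeddable optimal coupling. Since $\Ws(X_t) = \Ws(X,Y)$ for $t \in (0,1)$, the entropy is then $-\infty$ throughout the interior of the interpolation.

For a similar reason, Theorem \ref{thm:transport} does not conflict with the obstructions to lifting optimal couplings to matrices in \cite[\S 6.1]{GJNS} and \cite[\S 4.4]{JekelInfo}. It transports microstates from an interior time, and makes no assertion about extending a given microstate of $X$ to one of $(X,Y)$.

\subsection{Convex polynomials}

On each operator-norm ball, the potentials in Theorem \ref{thm:duality} (2) are uniform limits of functions $\tau(p(X))$. The proof does not show that these approximants can themselves be chosen convex, and we leave this open.

\begin{question}
Is every continuous mixture-affine element of $\cK$ a uniform limit of functions $X \mapsto \tau(p(X))$ that are convex on every $D_R(\cA)$?
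\end{question}

\end{document}
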